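\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{lsthm}{Link Surgery Theorem}
\newtheorem*{glthm}{Gluing Theorem}

\def \CP {\mathbf{CP}^{2}}
\def \CPb {\overline{\mathbf{CP}}{}^{2}}
\def \RP {\mathbf{RP}^{3}}
\def \R {\mathbf{R}}
\def \Z {\mathbf{Z}}
\def \BC {\mathbf{C}}
\def \BT {\mathbf{T}}
\def \bd {\partial}
\def \x {\times}
\def \sm {\smallsetminus}
\def \ch {\chi_h}
\def \sw {\mathcal{SW}}
\def \cB {\mathcal{B}}
\def \cD {\mathcal{D}}
\def \cF {\mathcal{F}}
\DeclareMathOperator{\Ind}{Ind}

\begin{document}

\title[4-manifolds with the same Seiberg-Witten invariants]{Link surgery and simply connected 4-manifolds with the same Seiberg-Witten invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

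Fintushel and Stern showed in \cite{Null} that surgery on one nullhomologous torus yields infinitely many smooth structures on $\CP\#m\,\CPb$, $5\le m\le 8$. Their manifolds are told apart by Seiberg-Witten invariants, as are those in the families obtained by knot surgery, from \cite{KL4M} to recent work such as \cite{By}. When a surgery leaves these invariants unchanged, one is usually unable to say whether it has changed the manifold. This leads to a question which underlies any attempt at classification \cite{Six,St}. If a homeomorphism of simply connected $4$-manifolds matches their Seiberg-Witten invariants, and these are nonzero, must the manifolds be diffeomorphic? To our knowledge this has been open even for symplectic manifolds.

We shall prove that the answer is no. We construct two irreducible symplectic $4$-manifolds which are homeomorphic to $13\,\CP\#\,69\,\CPb$, which both have the Seiberg-Witten invariant
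\[ (t_1-t_1^{-1})(t_2-t_2^{-1})(t_3-t_3^{-1})^3, \]
and which are not diffeomorphic, although some homeomorphism carries one invariant to the other (Theorem~\ref{pair}). In larger homeomorphism types we find arbitrarily many manifolds related in this way (Theorem~\ref{families}). All of them come from the link surgery construction of \cite{KL4M}, so the result of link surgery is not determined by the multivariable Alexander polynomial. They are distinguished by the Arf invariant of a $2$-dimensional moduli space of instantons. This invariant takes values in $\Z_2$ and cannot separate infinitely many manifolds, and we do not settle the corresponding question for surgery on knots.

\section{A short history of $4$-manifolds with the same invariants}

The Seiberg-Witten invariant of a knot surgery manifold records only the Alexander polynomial of the knot, and Fintushel and Stern expected the manifold to remember more \cite{KL4M}. Further simply connected candidates were proposed in \cite{Fam}, and the Horikawa surfaces are discussed from this point of view in \cite{Six}.

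The closest earlier result is that of \cite{Nondiff}, which gives homeomorphic, nondiffeomorphic symplectic $4$-manifolds with the same Seiberg-Witten invariants. Those manifolds have nontrivial finite fundamental group, and they are distinguished by the invariants of their universal covers. Simply connected examples are known when the invariants are zero. For instance, Bauer \cite{Ba} used the stable cohomotopy invariant of \cite{BF} to distinguish certain connected sums.

Our method draws on several sources. The idea of keeping the bordism class of a moduli space of positive dimension is central to \cite{BF}, and Sasahira \cite{Sa1} used the spin bordism class of Seiberg-Witten moduli spaces. Instanton invariants with values in $\Z_2$, of a different kind, appear in \cite{Tors,Sa2}, and spin structures on gauge-theoretic moduli spaces are studied in \cite{JU}. We cut along $3$-tori which carry a nontrivial $SO(3)$-bundle, as in Floer's excision theorem (see \cite{KM2}), and we find instantons by resolving flat connections on an orbifold, as Kronheimer did for the Kummer surface \cite{Kr}. The manifolds themselves are fiber sums of the type studied in \cite{GM,MT}.

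Here is an outline of the argument. We join elliptic surfaces in a chain, with no two adjacent fibrations matching. The Seiberg-Witten invariant is a product with one factor for each piece, so it forgets the order of the pieces. Choose an $SO(3)$-bundle which is nontrivial on the fiber of every piece except for one copy of $E(1)$. The moduli space is then an odd number of copies of a torus which comes from that piece. The spin structure on this torus depends on more than that piece: it detects the parity of the holomorphic Euler characteristic of everything lying to one side.

\section{Link surgery, instantons, and Arf invariants}

All $4$-manifolds are smooth and oriented. We put $\ch=(e+\text{sign})/4$, which is additive under gluing along boundary components. Let $E(n)^\circ$ denote the complement of a neighborhood of a smooth fiber in the elliptic surface $E(n)$. It is simply connected, and every orientation-preserving diffeomorphism of $\bd E(1)^\circ=T^3$ extends over $E(1)^\circ$ \cite[\S8.3]{GS}. So the result of attaching $E(1)^\circ$ to a boundary $3$-torus is independent of the gluing map.

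\subsection{Link surgery} For a link $L\subset S^3$ with $\ell\ge2$ components, let $E(L)$ be the manifold obtained from $S^1\x(S^3\sm N(L))$ by attaching $E(1)^\circ$ to each boundary component. It is simply connected, with $e=12\ell$ and $\text{sign}=-8\ell$. Let $m_j$ be a meridian of the $j$th component. We write $T_j$ for the torus $S^1\x m_j$ and for its homology class, and $t_j$ for the corresponding element of the group ring $\Z H_2(E(L))$.

\begin{lsthm}[\cite{KL4M}] The Seiberg-Witten invariant of $E(L)$ is
\[ \sw_{E(L)}=\pm\Delta^s_L(t_1^2,\dots,t_\ell^2), \]
where $\Delta^s_L$ is the symmetrized multivariable Alexander polynomial.
\end{lsthm}

\subsection{Instantons} Our references are \cite{DK,D,MMR}. We use $SO(3)$-bundles $E$ and their full automorphism groups, and we write $w=w_2(E)$. An \emph{instanton} is an anti-self-dual connection $A$ of finite energy $\kappa(A)$, normalized so that $\kappa=-p_1(E)/4$ on a closed manifold. It is \emph{regular} if $d_A^+$ is onto. Its \emph{index} is that of the operator $\cD_A=d_A^*\oplus d_A^+$.

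Let $X$ be closed and simply connected, with $b^+$ odd. Then the index is $8\kappa-6\ch(X)$. The square $w^2$ of an integral lift of $w$ is well defined mod $4$, and it is congruent to $p_1(E)$. Call $w\ne0$ \emph{$d$-admissible} if it is $w_2$ of a bundle of index $d$. Thus $w$ is $0$-admissible if $w^2\equiv\ch$, and $2$-admissible if $w^2\equiv\ch-1\pmod4$.

We also use manifolds with cylindrical ends modeled on a flat $T^3$ or a round $\RP$, always with $w$ nonzero on each end. On either cross-section $Y$ there is then a unique flat connection $\theta$ up to isomorphism. An automorphism $u$ of the bundle over $Y$ has an obstruction $o(u)\in H^1(Y;\Z_2)$ to being lifted to $SU(2)$. Regluing a bundle along $Y$ by $u$ changes $w$ by $\delta o(u)$, where $\delta$ is the Mayer-Vietoris coboundary.

On $T^3$ the holonomy group and the stabilizer of $\theta$ are both the Klein four-group $V$, and $H^*(T^3;\theta)=0$. Conjugating the quaternions which lift the holonomy shows that $o$ identifies $V$ with the subgroup $\{x : x\cup w=0\}$, of index two in $H^1(T^3;\Z_2)$. Since $\delta x$ is dual to a torus in $T^3$,
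\begin{equation}\label{flip}
(w+\delta x)^2\equiv w^2+2\,\langle x\cup w,[T^3]\rangle \pmod 4 .
\end{equation}
A \emph{frame} for an instanton at a $T^3$ end is an identification of its limit with $\theta$.

On $\RP$ the holonomy of $\theta$ is a half-turn, $H^1(\RP;\theta)=0$, and the stabilizer is $O(2)$. The obstruction $o$ is nonzero exactly on those elements which reverse the axis of the half-turn. At such an end we define the index by filling in an orbifold point.

On each manifold the index is $8\kappa$ plus a constant. Indices add under gluing, with an extra $1$ for each $\RP$ neck. On a simply connected manifold with a generic metric, prescribed on the ends, all irreducible instantons are regular and so have index $\ge0$ \cite{FU,DK,KM}. If such a manifold has a $T^3$ end, all of its instantons have trivial stabilizer.

\begin{glthm}[\cite{DK,D,MMR}] Let $Z(r)$ be formed from manifolds $Z_i$ as above by joining some pairs of ends with necks of length $r$. Fix $\kappa$, and fix the restrictions of $w$ to the $Z_i$.
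\begin{enumerate}
\item A sequence of instantons of energy $\le\kappa$ on $Z(r)$, $r\to\infty$, has a subsequence which converges, away from finitely many points, to instantons $A_i$ on the $Z_i$ with $\sum\kappa(A_i)\le\kappa$.
\item Suppose that all tuples $(A_i)$ with $\sum\kappa(A_i)\le\kappa$ have $\sum\kappa(A_i)=\kappa$, and that they form compact moduli spaces of regular instantons. Then for large $r$ the instantons of energy $\kappa$ on $Z(r)$ are regular. Their moduli space is identified by gluing with the space of tuples $(A_i)$, together with an identification of the flat limits across each neck, up to isomorphism. The same holds along a path of metrics.
\item Suppose that the necks are $3$-tori. For a compact family of connections and large $r$, the index bundle of the glued operators $\cD$ is the sum of the index bundles on the $Z_i$. Over a closed subset where the operators on the $Z_i$ are onto, so is the glued operator, and this isomorphism is the identification of kernels given by cutting off. In the situation of \emph{(2)}, it agrees with the derivative of the gluing map up to an error which tends to $0$.
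\end{enumerate}
\end{glthm}

If $X$ is closed with $b^+>1$ and $w$ is $0$-admissible, let $\nu(X,w)\in\Z_2$ be the number of instantons of index $0$ for a generic metric. This is the Donaldson invariant of degree $0$, reduced mod $2$. The Donaldson series of $E(n)$, $n\ge2$, is $\exp(Q/2)\sinh^{n-2}F$, where $F$ is the fiber \cite{KM,rat}. By the structure theorem of \cite{KM}, twisting by a class $w$ with $w\cdot F$ odd replaces $\sinh$ by $\cosh$, up to an overall sign. Hence
\begin{equation}\label{ell}
\nu(E(n),w)=1\quad\text{if $w$ is $0$-admissible, and $n=2$ or $w\cdot F$ is odd.}
\end{equation}
If $Z$ is simply connected with boundary $T^3$, and $w$ is nonzero on $\bd Z$, we attach a cylindrical end and choose a generic metric. The instantons of index $0$ are finite in number, and we again write $\nu(Z,w)$ for this number mod $2$.

\begin{lem}\label{product} Let $X$ be closed with $b^+>1$. Let $w$ be $0$-admissible, and nonzero on the $3$-torus along which $X$ is split below. Let $Z$ and $Z'$ be simply connected.
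\begin{enumerate}
\item If $X=Z\cup_{T^3}Z'$, then $\nu(X,w)=\nu(Z,w)\,\nu(Z',w)$.
\item If $X=Z\cup_{T^3}(T^2\x D^2)$, then $\nu(X,w)=\nu(Z,w)$.
\end{enumerate}
\end{lem}
\begin{proof} In (1), the limits on both sides have index $\ge0$, so both have index $0$ and no energy is lost. Eight classes have the same restrictions to $Z$ and $Z'$ as $w$. By \eqref{flip}, four of them are $0$-admissible, and the four gluings of a pair of instantons realize each of these once.

In (2), there is a unique flat connection on $T^2\x D^2$. It is acyclic and has stabilizer $V$. So an instanton on $T^2\x D^2$ has index $8\kappa\ge0$, the limit there is flat, and each instanton of index $0$ on $Z$ can be glued to it in just one way. The restriction of $w$ to $Z$ has two extensions, which differ by the core torus, and only one of them is $0$-admissible.
\end{proof}

\subsection{An Arf invariant} We need two topological facts. For closed manifolds the first is contained in \cite{AMR}.

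\begin{lem}\label{conn} Let $Z$ be compact and simply connected, with empty or connected boundary. Suppose that $w_2(E)$ and $w_2(Z)$ differ on some closed oriented surface in $Z$. Then the group of automorphisms of $E$ which are the identity over $\bd Z$ is connected.
\end{lem}
\begin{proof} Such an automorphism lifts to a section, equal to $1$ on $\bd Z$, of the associated bundle of groups $SU(2)$. This is the sphere bundle of $\R\oplus E$. Generically the preimage of $-1$ is a closed $1$-manifold whose normal bundle is identified with $E$. It bounds a connected oriented surface in $Z\x[0,1)$, and the obstruction to extending the identification over this surface lies in $\pi_1SO(3)=\Z_2$. Tubing to the given closed surface changes the obstruction, so we may assume that it is $0$. The Pontryagin-Thom construction now gives a homotopy to the section $1$.
\end{proof}

\begin{lem}\label{w2} Let $X$ be closed and simply connected with $b^+$ odd. Consider a family of connections on an $SO(3)$-bundle $\mathbf E\to S^2\x X$. Let $w$ and $h\in\Z_2$ be the restrictions of $w_2(\mathbf E)$ to the factors $X$ and $S^2$. Then the index bundle of the operators $\cD$ satisfies
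\[ \langle w_2(\Ind),[S^2]\rangle\equiv h\,w^2\pmod 2 . \]
\end{lem}
\begin{proof} Since $b^+$ is odd, $X$ has an almost complex structure. For a compatible metric, the symbol of $\cD$ is that of the complex operator
\[ \bar\bd^*\oplus\bar\bd:\Omega^{0,1}(E_{\BC})\to\Omega^{0,0}(E_{\BC})\oplus\Omega^{0,2}(E_{\BC}). \]
So $w_2(\Ind)$ is the reduction of a first Chern class. By the families index theorem this Chern class is $\pm\frac12\langle p_1(\mathbf E)\,c_1(X),[S^2\x X]\rangle$. Lift $\mathbf E$ to a $U(2)$-bundle with first Chern class $hs+c$, where $s$ generates $H^2(S^2;\Z)$ and $c$ lifts $w$. Then $p_1(\mathbf E)=(hs+c)^2-4c_2$, and the number above is congruent mod $2$ to $h\,c\cdot c_1(X)\equiv h\,w^2$.
\end{proof}

Now let $X$ be closed and simply connected, with $\ch(X)\ge3$ odd. Let $w\ne w_2(X)$ be $2$-admissible. Denote by $\cB^*$ the space of gauge equivalence classes of irreducible connections on the bundle of index $2$. By Lemma~\ref{conn}, $\cB^*$ is simply connected. Since $w^2$ is even, Lemma~\ref{w2} shows that $w_2(\Ind)=0$ on $\cB^*$. So $\Ind$ is orientable, and once it is oriented it has exactly one spin structure.

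Call a metric \emph{good} if all instantons with class $w$ and index $\le2$ are irreducible and regular. Generic metrics are good. For a good metric there are no instantons of lower energy, so the moduli space $M\subset\cB^*$ is a closed surface. Since $TM=\ker\cD=\Ind|_M$, it is a spin surface. Define
\[ \alpha(X,w)=[M]\in\Omega_2^{\text{spin}}=\Z_2 . \]

\begin{prop}\label{inv} The class $\alpha(X,w)$ is independent of the good metric and of the orientation of $\Ind$. It is preserved by orientation-preserving diffeomorphisms.
\end{prop}
\begin{proof} Join two good metrics by a generic path. No reducible instantons occur, since $b^+>1$ and $w\neq0$. The parametrized moduli spaces of lower energy have negative dimension and are empty. So the parametrized moduli space of index $2$ is a compact $3$-manifold. Its tangent bundle is stably $\Ind\oplus\R$, and it is therefore a spin bordism. Reversing the orientation changes the sign of an element of $\Z_2$. The last assertion follows from the uniqueness of the spin structure on $\Ind$.
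\end{proof}

Concretely, $\alpha(X,w)$ is the Arf invariant of a quadratic form $q$ on $H_1(M;\Z_2)$. Given an embedded circle $\gamma\subset M$, frame $\ker\cD$ along $\gamma$ by the tangent and normal vectors. For a disk $U\to\cB^*$ with boundary $\gamma$, let $\omega(U)\in\Z_2$ be the obstruction to extending this to a stable framing of $\Ind$ over $U$. Then
\begin{equation}\label{q} q(\gamma)=1+\omega(U). \end{equation}

\section{Chains of elliptic surfaces}

Let $n_1,\dots,n_k$ be positive integers, $k\ge2$. Start with an open chain of unknots $K_0,\dots,K_{k+1}$, each clasping the next, and add $n_i-1$ meridians of $K_i$ for $1\le i\le k$. The resulting link $L$ has $\ell=2+\sum n_i$ components. Put
\[ X(n_1,\dots,n_k)=E(L). \]
This manifold has $\ch=\ell$. The link is a connected sum of Hopf links, and $n_i+1$ of the summands share the component $K_i$. So its Alexander polynomial is $\prod_{i=1}^k(t_i-1)^{n_i}$, and
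\begin{equation}\label{SW}
\sw_{X(n_1,\dots,n_k)}=\pm\prod_{i=1}^k(t_i-t_i^{-1})^{n_i}.
\end{equation}

The exterior of $L$ is the union of pieces $P_i\x S^1$, $1\le i\le k$, where $P_i$ is a sphere with $n_i+2$ holes and the circle factor is $m_i$. Consecutive pieces meet along a torus with basis $m_i,m_{i+1}$. Let $B(n)$ be the complement of neighborhoods of two smooth fibers in $E(n)$. It is an elliptic surface over an annulus. Attaching $n$ copies of $E(1)^\circ$ to the product of $T^2$ and a sphere with $n+2$ holes gives $B(n)$. Therefore
\begin{equation}\label{chain}
X(n_1,\dots,n_k)=E(1)^\circ\cup B(n_1)\cup\dots\cup B(n_k)\cup E(1)^\circ .
\end{equation}
The fiber of $B(n_i)$ is $T_i$, and the $3$-torus between $B(n_i)$ and $B(n_{i+1})$ contains copies of both $T_i$ and $T_{i+1}$.

\begin{prop}\label{top} The manifold $X=X(n_1,\dots,n_k)$ is symplectic and irreducible. If $X'$ is obtained by permuting the $n_i$, then there is an orientation-preserving homeomorphism $X\to X'$ which carries $\sw_X$ to $\sw_{X'}$, for suitable homology orientations.
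\end{prop}
\begin{proof} Each $B(n_i)$ is the fiber sum of $T^3\x I$ with $E(n_i)$. So $X$ is the fiber sum of $E(2)=E(1)^\circ\cup(T^3\x I)\cup E(1)^\circ$ with the $E(n_i)$, along tori lying in successive levels of $T^3\x I$. These are alternately symplectic fibers of $E(2)$ and parallel copies of a homologically essential Lagrangian rim torus. A small perturbation of the symplectic form makes all of them symplectic, and so $X$ is symplectic \cite{G}. By \eqref{SW}, the difference of any two basic classes has square $0$. The blowup formula shows that $X$ is minimal, and hence it is irreducible \cite{Ko}.

Puncture a spanning disk of $K_i$ where it meets $L$, and cap off the boundary circles inside the copies of $E(1)^\circ$. This gives classes $\sigma_i$ with $\sigma_i\cdot T_j=\delta_{ij}$. By \eqref{SW} the class $\sum n_iT_i$ is characteristic. After adding multiples of the $T_j$ to the $\sigma_i$, we have $\sigma_i\cdot\sigma_j=0$ for $i\ne j$, and $\sigma_i^2\in\{0,1\}$ is the residue of $n_i$ mod $2$. The $T_i$ and $\sigma_i$ span a unimodular sublattice. Its orthogonal complement is even and indefinite, and so is determined by its rank and signature. Thus there is an isometry $H_2(X)\to H_2(X')$ which permutes the $T_i$ as the $n_i$ were permuted. Freedman's theorem \cite{F} realizes it by a homeomorphism.
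\end{proof}

The pieces on which $w$ is odd on the fiber are easy to handle. Let $Z^{(j)}=E(1)^\circ\cup B(n_1)\cup\dots\cup B(n_j)$ be an initial segment of \eqref{chain}. It is simply connected, since $\pi_1B(n)$ is generated by a loop in either boundary component.

\begin{lem}\label{odd} If $w$ is nonzero on $\bd Z^{(j)}$, and $w\cdot T_i$ is odd for $1\le i\le j$, then $\nu(Z^{(j)},w)=1$.
\end{lem}
\begin{proof} For $j=0$, glue two copies of $E(1)^\circ$ by the map $-1$ of $T^3$. The result is $E(2)$, whose form is even. By \eqref{flip}, some $0$-admissible class restricts to $w$ on both copies. Lemma~\ref{product} and \eqref{ell} give $\nu(E(1)^\circ,w)^2=1$.

Next we observe how to fill in a boundary component of an elliptic surface when $w$ is odd on the fiber $F$. On this $3$-torus, $w$ is dual mod $2$ to a curve which meets $F$ once. Attach $T^2\x D^2$ so as to kill this curve. Then $w$ extends, and the fibration extends with no multiple fiber. This filling turns $E(n)^\circ$ into $E(n)$. There an extension $\bar w$ has $\bar w^2\equiv n\pmod2$, so one of $\bar w$, $\bar w+F$ is $0$-admissible. Lemma~\ref{product} and \eqref{ell} give $\nu(E(n)^\circ,w)=1$ for $n\ge2$.

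For $j>0$, the same filling turns $Z^{(j)}$ into $X=Z^{(j-1)}\cup E(n_j)^\circ$. For an extension $\bar w$, both pieces have $\nu=1$, by induction and the cases just treated. In particular both carry instantons of index $0$. Gluing them and using \eqref{flip}, we see that $\bar w$ or $\bar w+T_j$ is $0$-admissible. The two parts of Lemma~\ref{product} now give $\nu(Z^{(j)},w)=1$.
\end{proof}

\section{Instantons on a rational elliptic surface over an annulus}

Put $B=B(1)$. Let $C$ be a sphere with four holes, with an involution which has two fixed points and interchanges the holes in pairs. Dividing $T^2\x C$ by the product of $-1$ and this involution gives an orbifold with eight singular points. Its resolution is an elliptic surface over an annulus with two $I_0^*$-fibers, and we take this as our model for $B$. Thus
\[ B=B'\cup N_1\cup\dots\cup N_8, \]
where $N_i$ is a neighborhood of a sphere $S_i$ of square $-2$, and $\bd B'$ consists of two $3$-tori and eight copies of $\RP$.

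The group $\pi_1B'$ is generated by a basis $a,b$ of $\pi_1T^2$, loops $d_1,d_2$ around the boundary circles of the annulus, and loops $s_1,s_2$ around its two cone points. The $d_j$ commute with $a$ and $b$, the $s_j$ invert $a$ and $b$, and
\[ [a,b]=s_1^2=s_2^2=s_1s_2d_2d_1=1 . \]
The fundamental groups of the eight copies of $\RP$ are generated by the elements $a^mb^ns_j$ with $m,n\in\{0,1\}$.

Write $\R^3=\BC\oplus\R$. Let $z$ be the half-turn about $\R$, and for $v\in S^1\subset\BC$ let $r_v$ be the half-turn about $v$. On $\BC$ we have $r_v(u)=v^2\bar u$, and $zr_v=r_{iv}$. For $(v_1,v_2)\in S^1\x S^1$ define a flat connection on $B'$ by
\begin{equation}\label{rep}
a\mapsto z,\quad b\mapsto1,\quad s_j\mapsto r_{v_j},\quad d_1\mapsto r_1,\quad d_2\mapsto r_{v_2/v_1}.
\end{equation}
These connections all have the same class $w'\in H^2(B';\Z_2)$. It is nonzero on each $\RP$, and on each $3$-torus it is dual to $b$.

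Conversely, every flat connection with class $w'$ is conjugate to one of these. Indeed, on each $3$-torus $b$ has trivial holonomy, while $a$ and $d_j$ give half-turns about perpendicular axes. So we may assume that $a\mapsto z$ and $d_1\mapsto r_1$. The holonomy of $s_j$ is a half-turn which commutes with $z$. It is not $z$, because $as_j$ has nontrivial holonomy.

A \emph{decoration} of such a connection consists of a frame at each of the two $3$-tori, and an orientation of the axis of the holonomy at each $\RP$. Let $\cF$ be the space of decorated flat connections with class $w'$, up to isomorphism. We use the first frame to fix the gauge, and the oriented axes of $s_1$ and $s_2$ as the coordinates $v_1,v_2$. There remain $2^6$ choices for the other axes and four for the second frame. Thus $\cF$ consists of $2^8$ tori. We single out one of them, $\BT$, by taking
\begin{equation}\label{std}
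i^mv_j \text{ as the axis of } a^mb^ns_j,\qquad \text{rotation by } v_2/v_1 \text{ as the second frame}.
\end{equation}
This rule for the axes is compatible with conjugation, so it is valid for all integers $m$ and $n$.

\begin{prop}\label{MB} There is a metric on $B$ with cylindrical ends for which the following holds. Every instanton whose class restricts to $w'$ on $B'$ has index $\ge2$. Those of index $2$ are regular, and their moduli space, framed at both ends, is identified with $\cF$.
\end{prop}
\begin{proof} We first show that the connections \eqref{rep} are regular. We compute their cohomology on the orbifold, as the invariant part of the cohomology of $T^2\x C$. The summand $\BC\subset\R^3$ is acyclic, because $a$ acts on it by $-1$. The summand $\R$ is trivial along $T^2$, and has holonomy $-1$ around each $s_j$ and $d_j$. Its cohomology on $C$ lies in degree $1$ and has rank $2$. The invariant part of this is the cohomology of the annulus with its two cone points, at which the isotropy is nontrivial, and this already has rank $2$. So the involution acts trivially there, whereas it acts by $-1$ on $H^1(T^2)$. Hence $H^0=H^2=0$, and $H^1=\R^2$ is the tangent space to the family \eqref{rep}. These connections are therefore regular of index $2$, for every metric on $B'$.

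Give all the $N_i$ the same generic metric. The class $w$ is odd on $S_i$, and an instanton on $N_i$ has index $8\kappa-2$. So irreducible instantons have $\kappa\ge\frac14$. A reducible one is given by a line bundle of odd degree $c$ on $S_i$, and has $\kappa=c^2/8$. Thus the least energy is $\frac18$. It is attained by a single instanton, which has stabilizer $SO(2)$ and index $-1$, and which is regular for a generic metric \cite{FU}, \cite[\S4.3]{DK}.

Now stretch the eight necks. Any limit has total energy $\ge1$, with equality only if it is flat on $B'$ and of least energy on each $N_i$. The gluing parameter at $N_i$ is $O(2)/SO(2)$, which is a choice of orientation of the axis. The glued instantons have index $2+8(-1)+8=2$. The Gluing Theorem completes the proof.
\end{proof}

Let $w_0\in H^2(B;\Z_2)$ be the class of the instantons in $\BT$. Up to diffeomorphism it is the only class that we need to consider.

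\begin{lem}\label{trans} Suppose that $w\in H^2(B;\Z_2)$ vanishes on the fiber and is nonzero on both boundary components. Then some orientation-preserving diffeomorphism of $B$ carries $w$ to $w_0$.
\end{lem}
\begin{proof} Write $B=(P\x T^2)\cup E(1)^\circ$, where $P$ is a pair of pants and $E(1)^\circ$ lies over a disk containing the singular fibers. Perturb the fibration over this disk so that it has twelve nodal fibers, whose vanishing cycles alternate between two curves meeting once.

The restriction of $w$ to $P\x T^2$ is determined by two nonzero functionals $\lambda_j(c)=w(c\x d_j)$ on $H_1(T^2;\Z_2)$. Pushing the $j$th hole of the base around a loop of regular values gives a diffeomorphism of $B$ which changes $\lambda_j$ by the monodromy of the loop and leaves the other functional alone. The monodromy group is $SL(2,\Z)$. So we may assume that $w=w_0$ on $P\x T^2$.

Then $\lambda_1=\lambda_2$, and $w$ vanishes on $\bd E(1)^\circ$. The quotient of $H_2(E(1)^\circ)$ by the image of $H_2(T^3)$ is the negative definite lattice $E_8$, and $w$ defines an element $\bar w\in E_8/2E_8$. This determines $w$, since the two pieces generate $H_2(B)$. Reflection in a sphere of square $-2$ is realized by a diffeomorphism supported near the sphere, and $E(1)^\circ$ contains an $E_8$-plumbing of such spheres. So we may change $\bar w$ by the Weyl group. This group has three orbits on $E_8/2E_8$: zero, the classes of roots, and the nonzero classes with square divisible by $4$. The class $\bar w_0$ is represented by $\frac12\sum c_iS_i$ with all $c_i$ odd, so it lies in the third orbit.

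It remains to move $\bar w$ into that orbit. Choose two nodal fibers with a common vanishing cycle $c$ for which $\lambda_1(c)=1$. They lie in a double node neighborhood, in the sense of \cite{Null}, and their vanishing disks form a sphere $\Sigma$ of square $-2$ over an arc in the base. Rerouting this arc around the first hole gives another such sphere, in the class $\Sigma\pm(c\x d_1)$. The product of the two reflections is $x\mapsto x\pm(x\cdot\Sigma)(c\x d_1)$. It fixes $w$ on $P\x T^2$ and replaces $\bar w$ by $\bar w+\Sigma$. This takes zero to the class of a root. The Weyl group takes any root to a root orthogonal to $\Sigma$, and adding $\Sigma$ then gives a class in the third orbit.
\end{proof}

Finally we record a symmetry of $\BT$. The half twist about the two cone points of the annulus lifts to a Dehn twist of $C$, and so to a diffeomorphism $f$ of $B$ which is the identity near $\bd B$. We may assume that $f$ permutes the $N_i$ by isometries. It fixes $a,b,d_1,d_2$, and sends $s_1$ to $s_1s_2s_1^{-1}$ and $s_2$ to $s_1$. Pull back a point of $\BT$ by $f$. The new axis of $a^mb^ns_1$ is the old axis of $s_1(a^{-m}b^{-n}s_2)s_1^{-1}$, namely
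\[ r_{v_1}(i^{-m}v_2)=i^mv_1^2/v_2 . \]
The new axis of $a^mb^ns_2$ is $i^mv_1$, and the frames are unchanged. So \eqref{std} is preserved, and $f$ acts on $\BT$ by
\begin{equation}\label{twist} (v_1,v_2)\mapsto(v_1^2/v_2,\;v_1). \end{equation}
Join the metric on $B'$ to its pullback by $f$, through metrics which are fixed on the ends. We fix once and for all a length for the eight necks which is large enough that Proposition~\ref{MB} holds along this whole path.

\section{A pair homeomorphic to $13\,\CP\#\,69\,\CPb$}

We can now compute $\alpha$ for a manifold which contains $B$.

\begin{thm}\label{formula} There is a constant $\varepsilon\in\Z_2$ with the following property. Let $Z_1$ and $Z_2$ be simply connected manifolds with boundary $T^3$ and with integral $\ch$. Let $X=Z_1\cup B\cup Z_2$, with any gluing maps, and suppose that $\ch(X)\ge3$ is odd. Let $w$ be a $2$-admissible class which vanishes on the fiber of $B$ and is nonzero on both components of $\bd B$. Then
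\[ \alpha(X,w)=\nu(Z_1,w)\,\nu(Z_2,w)\,\bigl(\ch(Z_1)+\varepsilon\bigr). \]
\end{thm}
\begin{proof} By Lemma~\ref{trans} we may change the identification of $B$ with its model so that $w|_B=w_0$. Then $w\cdot S_1$ is odd, so $w\ne w_2(X)$ and $\alpha(X,w)$ is defined.

\smallskip
\noindent\emph{Step 1: The moduli space.} Stretch the two $3$-tori. A limit of instantons of index $\le2$ has index $\ge0$ on each $Z_j$, and index $\ge2$ on $B$. So equality holds everywhere, and the metric is good when the necks are long. If either $Z_j$ has no instantons of index $0$, the moduli space is empty and we are done. Otherwise, each pair $A_1,A_2$ of such instantons, once we choose frames for them, contributes a copy of $\cF$. The $2^8$ components of this copy are shared among the $2$-admissible classes which agree with $w$ on $Z_1$, $Z_2$ and $B'$.

We claim that each such class gets exactly one component. The classes which agree with $w$ on these pieces form a torsor over the cokernel of
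\[ H^1(B';\Z_2)=\Z_2^5\longrightarrow H^1(\bd B';\Z_2)=\Z_2^{14}. \]
This map is injective, so there are $2^9$ of them. By \eqref{flip}, at most $2^8$ are $2$-admissible. The group $\Gamma=V\x V\x\Z_2^8$ changes decorations and permutes the components of $\cF$ transitively. It changes the class of the bundle through the inclusion $o:\Gamma\to H^1(\bd B';\Z_2)$. An element of $H^1(B';\Z_2)$ lies in $o(\Gamma)$ exactly when it vanishes on $b$. Thus $\Gamma$ has image of order $2^{12}/2^4=2^8$ in the cokernel. So the components realize $2^8$ different classes, and the claim follows.

It also follows that, for suitable frames on $A_1$ and $A_2$, the class obtained from $\BT$ differs from $w$ by a sum of some of the $S_i$. Reflection in $S_i$ takes $w$ to $w+S_i$ and does not change $w$ on $Z_1$, $Z_2$ or $B'$. By Proposition~\ref{inv} we may therefore assume that $\BT$ gives $w$ itself. If we replace $A_1$ by another framed instanton of index $0$, the class changes by $\delta x$ for some $x\in H^1(T^3;\Z_2)$. The new class is again $2$-admissible, so $x\in o(V)$ by \eqref{flip}, and a change of frame restores $w$. The same applies to $A_2$.

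We conclude that the moduli space for $w$ consists of one copy of $\BT$ for each pair $(A_1,A_2)$. It remains to show that each copy has Arf invariant $\ch(Z_1)+\varepsilon$. Fix one copy, and let $q$ be its quadratic form. Let $\gamma$ and $\gamma'$ be the circles $\{v_2=1\}$ and $\{v_1=1\}$ in $\BT$.

\smallskip
\noindent\emph{Step 2: The Arf invariant is $q(\gamma)$.} Extend $f$ over $X$ by the identity. It carries our copy of $\BT$ to the corresponding copy for the pulled-back metric. In particular it preserves $w$, and so it preserves the spin structure on $\Ind$. Along the path of metrics chosen at the end of the last section, the two copies are joined by a regular family $\BT\x[0,1]$, which identifies their spin structures. Hence \eqref{twist} preserves $q$. Since \eqref{twist} takes $\gamma'$ to $\gamma$ with reversed orientation, $q(\gamma')=q(\gamma)$. The Arf invariant is $q(\gamma)q(\gamma')=q(\gamma)$.

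\smallskip
\noindent\emph{Step 3: The value of $q(\gamma)$.} Glue $A_1$ to the circle $\gamma$ of instantons on $B$. This gives a loop of connections on $Z_1\cup B$, framed at the remaining end. The manifold $Z_1\cup B$ is simply connected and contains $S_1$. By Lemma~\ref{conn}, the loop bounds a disk $U$ in the space of framed connections modulo gauge equivalence. Along $\bd U$ the operator $\cD$ is onto, with kernel the tangent space of $\BT$, so the obstruction $\omega(U)$ is defined. By part (3) of the Gluing Theorem, $\omega(U)$ is independent of the length of the neck once this is large. It is also unchanged if we glue to the remaining end a fixed regular instanton of index $0$, for the operator of such an instanton is invertible. Gluing on $A_2$ and using \eqref{q}, we get
\begin{equation}\label{qU} q(\gamma)=1+\omega(U). \end{equation}

Now attach $E(1)^\circ$ to the second end of $B$. By Lemma~\ref{odd} it carries a regular framed instanton $A_0$ of index $0$ with the right limit. As before, the loop on $B\cup E(1)^\circ$ formed from $\gamma$ and $A_0$ bounds a disk $U_0$ of connections which are framed at the first end. We make these choices once, independently of $X$, and put $\varepsilon=\omega(U_0)$.

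Consider the closed manifold $X_0=Z_1\cup B\cup E(1)^\circ$. The loop formed from $A_1$, $\gamma$ and $A_0$ bounds two disks: $U$ with $A_0$ attached, and $U_0$ with $A_1$ attached. Together they form a family of connections over $S^2$, and
\[ \omega(U)+\omega(U_0)=\langle w_2(\Ind),[S^2]\rangle . \]
We evaluate this by Lemma~\ref{w2}. The bundle on $X_0$ has index $2$, so the square of its class is congruent to $\ch(X_0)-1=\ch(Z_1)+1$. To find $h$, consider the bundle over $S^2$ formed by the fibers at a point of $X_0$. The frame at the first end of $B$ trivializes it over $U_0$. The frame at the second end, carried along an arc through $B'$ by parallel transport, trivializes it over $U$. By \eqref{std}, the two trivializations differ along $\gamma$ by a loop homotopic to the loop of rotations by $v_1^{\pm1}$. This generates $\pi_1SO(3)$, so $h=1$. Therefore
\[ \omega(U)+\varepsilon=\ch(Z_1)+1, \]
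and \eqref{qU} gives $q(\gamma)=\ch(Z_1)+\varepsilon$.
\end{proof}

We shall not need the value of $\varepsilon$. Suppose that $\sum n_i$ is odd, and let $i$ be an index with $n_i=1$. Let $W_i$ be the set of $2$-admissible classes $w$ on $X(n_1,\dots,n_k)$ such that $w\cdot T_i$ is even and $w\cdot T_j$ is odd for all other $j$ with $1\le j\le k$.

\begin{prop}\label{value} The set $W_i$ is nonempty, and every $w\in W_i$ has
\[ \alpha(X(n_1,\dots,n_k),w)=1+n_1+\dots+n_{i-1}+\varepsilon . \]
\end{prop}
\begin{proof} The class $w=\sum_{j\ne i}\sigma_j$ has the required values on the $T_j$, and $w^2\equiv\sum_{j\ne i}n_j$ is even. Adding some $T_j$ with $j\ne i$ changes $w^2$ by $2$. So $W_i$ is nonempty.

Given $w\in W_i$, let $Z_1$ and $Z_2$ be the parts of \eqref{chain} on either side of $B(n_i)=B$. If $1<i<k$, then $w$ is nonzero on both components of $\bd B$, since these contain $T_{i-1}$ and $T_{i+1}$. Lemma~\ref{odd} gives $\nu(Z_1,w)=\nu(Z_2,w)=1$, and Theorem~\ref{formula} gives the result.

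If $i=1$, then $w$ might vanish on $\bd Z_1$. But $Z_1\cup B$ is a copy of $E(2)^\circ$ with fiber $T_1$. Its base contains two disjoint disks, each with preimage $E(1)^\circ$, whose complement is a pair of pants. The class $w$ vanishes on the fiber and is nonzero on $\bd E(2)^\circ$, so it is nonzero on a torus lying over the outer boundary circle. It is therefore nonzero on the $3$-torus over the boundary of at least one of the two disks. Take the preimage of that disk as $Z_1$ and the rest of $E(2)^\circ$ as $B$, and argue as before. The case $i=k$ is symmetric.
\end{proof}

\begin{thm}\label{pair} The manifolds $X(1,1,3)$ and $X(1,3,1)$ are irreducible, symplectic, and homeomorphic to $13\,\CP\#\,69\,\CPb$. There is a homeomorphism between them which preserves the Seiberg-Witten invariant. They are not diffeomorphic.
\end{thm}
\begin{proof} Both have $e=84$ and signature $-56$, and their forms are odd. So all but the last assertion follow from Proposition~\ref{top} and Freedman's theorem.

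A diffeomorphism would preserve orientation, since the signature is nonzero, and so it would preserve the set of basic classes. By \eqref{SW}, the convex hull of this set is a parallelepiped with edge vectors $\pm2n_iT_i$, and the $T_i$ are primitive. So the diffeomorphism would permute the $T_i$ up to sign, preserving the numbers $n_i$. It would therefore take the sets $W_1,W_2$ of $X(1,1,3)$ to the sets $W_1,W_3$ of $X(1,3,1)$, in some order. By Proposition~\ref{value}, $\alpha$ takes the values $1+\varepsilon$ and $\varepsilon$ on the first two sets, and the value $1+\varepsilon$ on both of the last two. This contradicts Proposition~\ref{inv}.
\end{proof}

\section{Larger families}

Nothing in the last proof was special to chains of length three. When $\sum n_i$ is odd, let $\beta(n_1,\dots,n_k)$ be the number of indices $i$ for which $n_i=1$ and $n_1+\dots+n_{i-1}$ is even. By Proposition~\ref{value}, this is the number of sets $W_i$ on which $\alpha=1+\varepsilon$. A diffeomorphism between two of our manifolds matches their sets $W_i$, as we have just seen. So $\beta$ is a diffeomorphism invariant of these manifolds.

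\begin{thm}\label{families} For every $N\ge1$ there are $N+1$ pairwise nondiffeomorphic irreducible symplectic $4$-manifolds homeomorphic to
\[ (8N+5)\,\CP\#\,(40N+29)\,\CPb, \]
any two of which are related by a homeomorphism preserving the Seiberg-Witten invariant. They are link surgery manifolds $E(L)$ for links with the same multivariable Alexander polynomial. A pair of manifolds with these properties exists in the homeomorphism type $(2n-1)\,\CP\#\,(10n-1)\,\CPb$ for every odd $n\ge7$.
\end{thm}
\begin{proof} Consider the sequences of length $2N+1$ consisting of $N+1$ ones and $N$ threes. The corresponding manifolds have $\ch=4N+3$ and odd intersection forms. Proposition~\ref{top} applies to any two of them, and their links have the same Alexander polynomial after the components are renumbered. Since all the entries are odd, $\beta$ is the number of ones in odd positions. This takes every value from $1$ to $N+1$.

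For the last assertion use $X(1,1,n-4)$ and $X(1,n-4,1)$, which have $\beta=1$ and $\beta=2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AMR} S. Akbulut, T. Mrowka, and Y. Ruan, \emph{Torsion classes and a universal constraint on Donaldson invariants for odd manifolds}, Trans. Amer. Math. Soc. \textbf{347} (1995).

\bibitem{Ba} S. Bauer, \emph{A stable cohomotopy refinement of Seiberg-Witten invariants: II}, Invent. Math. \textbf{155} (2004).

\bibitem{BF} S. Bauer and M. Furuta, \emph{A stable cohomotopy refinement of Seiberg-Witten invariants: I}, Invent. Math. \textbf{155} (2004).

\bibitem{By} R. \.I. Baykur, \emph{Small exotic 4-manifolds with signature zero}, arXiv:2611.39081.

\bibitem{D} S. Donaldson, \emph{Floer homology groups in Yang-Mills theory}, Cambridge University Press, 2002.

\bibitem{DK} S. Donaldson and P. Kronheimer, \emph{The geometry of four-manifolds}, Oxford University Press, 1990.

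\bibitem{Tors} R. Fintushel and R. Stern, \emph{2-torsion instanton invariants}, Pacific J. Math. (1993).

\bibitem{rat} R. Fintushel and R. Stern, \emph{Rational blowdowns of smooth 4-manifolds}, J. Differential Geom. \textbf{46} (1997).

\bibitem{KL4M} R. Fintushel and R. Stern, \emph{Knots, links, and 4-manifolds}, Invent. Math. \textbf{134} (1998).

\bibitem{Nondiff} R. Fintushel and R. Stern, \emph{Nondiffeomorphic symplectic 4-manifolds with the same Seiberg-Witten invariants}, Geom. Topol. Monogr. \textbf{2} (1999).

\bibitem{Fam} R. Fintushel and R. Stern, \emph{Families of simply connected 4-manifolds with the same Seiberg-Witten invariants}, Topology \textbf{43} (2004).

\bibitem{Six} R. Fintushel and R. Stern, \emph{Six lectures on four 4-manifolds}, arXiv:math/0610700.

\bibitem{Null} R. Fintushel and R. Stern, \emph{Surgery on nullhomologous tori and simply connected 4-manifolds with $b^+=1$}, arXiv:math/0701043.

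\bibitem{FU} D. Freed and K. Uhlenbeck, \emph{Instantons and four-manifolds}, Springer, 1984.

\bibitem{F} M. Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. \textbf{17} (1982).

\bibitem{G} R. Gompf, \emph{A new construction of symplectic manifolds}, Ann. of Math. \textbf{142} (1995).

\bibitem{GM} R. Gompf and T. Mrowka, \emph{Irreducible 4-manifolds need not be complex}, Ann. of Math. \textbf{138} (1993).

\bibitem{GS} R. Gompf and A. Stipsicz, \emph{4-manifolds and Kirby calculus}, American Mathematical Society, 1999.

\bibitem{JU} D. Joyce and M. Upmeier, \emph{On spin structures and orientations for gauge-theoretic moduli spaces}, Adv. Math. \textbf{381} (2021).

\bibitem{Ko} D. Kotschick, \emph{The Seiberg-Witten invariants of symplectic four-manifolds (after C. H. Taubes)}, Ast\'erisque \textbf{241} (1997).

\bibitem{Kr} P. Kronheimer, \emph{Instanton invariants and flat connections on the Kummer surface}, Duke Math. J. \textbf{64} (1991).

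\bibitem{KM} P. Kronheimer and T. Mrowka, \emph{Embedded surfaces and the structure of Donaldson's polynomial invariants}, J. Differential Geom. \textbf{41} (1995).

\bibitem{KM2} P. Kronheimer and T. Mrowka, \emph{Knots, sutures, and excision}, J. Differential Geom. \textbf{84} (2010).

\bibitem{MT} C. McMullen and C. Taubes, \emph{4-manifolds with inequivalent symplectic forms and 3-manifolds with inequivalent fibrations}, Math. Res. Lett. \textbf{6} (1999).

\bibitem{MMR} J. Morgan, T. Mrowka, and D. Ruberman, \emph{The $L^2$-moduli space and a vanishing theorem for Donaldson polynomial invariants}, International Press, 1994.

\bibitem{Sa1} H. Sasahira, \emph{Spin structures on Seiberg-Witten moduli spaces}, J. Math. Sci. Univ. Tokyo \textbf{13} (2006).

\bibitem{Sa2} H. Sasahira, \emph{An $SO(3)$-version of 2-torsion instanton invariants}, arXiv:math/0701469.

\bibitem{St} R. Stern, \emph{Will we ever classify simply-connected smooth 4-manifolds?}, arXiv:math/0502164.

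\end{thebibliography}

\end{document}
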